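# Multi-solitons of the energy-critical wave equation in dimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** Martel and Merle conjectured that the focusing cubic wave equation on $\mathbb R^{1+4}$ has no solution converging to a sum of two or more ground-state travelling waves with distinct velocities. We prove that such a solution exists if and only if the vector of signed scales lies in the kernel of an explicit matrix $A$ determined by the velocities. No rate of convergence is assumed. The conjecture is therefore true for two and three solitons, and false for every larger number. We also construct pure multi-solitons with arbitrary distinct velocities, whose scales behave like $(\log t)^{-\kappa}$ with $\kappa$ an eigenvalue of $A$.

## 1. Introduction

We study
$$\partial_t^2u-\Delta u=u^3,\qquad x\in\mathbb R^4. \tag{1.1}$$
Let $\mathcal E=\dot H^1\times L^2$, with norm $\|\cdot\|$. Solutions satisfy $\vec u=(u,u_t)\in C_t\mathcal E$ and $u\in L^3_{t,\rm loc}L^6_x$. The ground state is $W=(1+|x|^2/8)^{-1}$.

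Fix $N\ge2$ distinct velocities $\ell_k\in\mathbb R^4$ with $|\ell_k|<1$. Put $\gamma_k=(1-|\ell_k|^2)^{-1/2}$, and let $B_k$ multiply the component along $\ell_k$ by $\gamma_k$. For a *signed* scale $\lambda_k\ne0$ and $y_k\in\mathbb R^4$, the travelling waves are
$$W_k[\lambda_k,y_k]=\frac{8\lambda_k}{8\lambda_k^2+|B_k(x-\ell_kt-y_k)|^2},\qquad \vec W_k=(W_k,-\ell_k\cdot\nabla W_k).$$
A pure multi-soliton is a solution such that
$$\Big\|\vec u(t)-\sum_k\vec W_k[\lambda_k,y_k](t)\Big\|\to0\qquad(t\to+\infty). \tag{1.2}$$
The parameters may be constant or may depend on time, as in the sequential soliton resolution theorem [DJKM].

### Previous results

In dimension five, Martel and Merle constructed multi-solitons with constant parameters, first for two solitons or collinear velocities [MM1], then in general [MM2]. They classified the collinear ones under the assumed convergence rate $t^{-1/2-\epsilon}$ [MM3].

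In [MM1, §1.2] they conjectured that no multi-soliton with constant parameters exists in dimensions three and four, for any $N\ge2$. They noted that a proof would need a priori information on arbitrary multi-solitons, which was itself an open problem.

In dimension three, Kadar [Ka] constructed pure multi-solitons with logarithmically corrected paths, for configurations whose leading interactions cancel. He conjectured that convergence of the scales requires this cancellation.

In dimension four, Yuan [Y] constructed collinear multi-solitons from a faster decaying excited state, and restated the conjecture for $W$. Gu, Jendrej and Zhao [GJZ] constructed solutions with ground states concentrating at fixed, symmetrically placed points. To my knowledge, neither existence nor nonexistence of (1.2) was known in dimension four for any distinct velocities.

### Results

Define a symmetric $N\times N$ matrix by
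$$A_{kk}=0,\qquad A_{jk}=\frac{2}{\gamma_j^2\gamma_k^2(1-\ell_j\cdot\ell_k)^2-1}>0\quad(j\ne k).$$

**Theorem 1 (existence).** *Let $Aa=\kappa a$, where $a\in\mathbb R^N$ has no zero entry, and let $y_k^\infty\in\mathbb R^4$. There is a solution of (1.1) on some interval $[T_0,\infty)$ with*
$$\Big\|\vec u(t)-\sum_k\vec W_k\big[a_k(\log t)^{-\kappa},y_k^\infty\big](t)\Big\|\le C(\log t)^{-1/3}.$$

**Theorem 2 (rigidity).** *There is an absolute constant $\delta>0$ with the following property. Suppose a solution satisfies (1.2) with continuous parameters. Suppose that $\lambda_k$, $y_k$ and $\lambda_j/\lambda_k$ are bounded, and that $|\lambda_k(t)|\ge t^{-\delta}$ for large $t$. Then*
$$(\log t)^{\kappa}\lambda(t)\to a,$$
*where $\kappa\ge0$, $Aa=\kappa a$, and $a$ has no zero entry.*

**Corollary 3.**

1. *For any distinct velocities there is a pure multi-soliton, with positive scales tending to zero.*
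2. *A solution satisfying (1.2) with given constant parameters exists if and only if $A\lambda=0$.*
3. *In dimension four, the Martel–Merle conjecture is true for $N=2,3$ and false for every $N\ge4$.*

*Proof.* Part 1 follows from Theorem 1 and the Perron–Frobenius theorem. Part 2 is the case $\kappa=0$ of Theorems 1 and 2. For $N=2,3$, the determinant of $A$ is $-A_{12}^2$ and $2A_{12}A_{13}A_{23}$ respectively, so $\ker A=0$.

For $m\ge2$, consider the two polygons
$$\ell_j^\pm=\big(\pm p,\ q\cos\tfrac{2\pi j}m,\ q\sin\tfrac{2\pi j}m,\ 0\big),\qquad p,q>0,\quad p^2+q^2<1.$$
Let $A_{\rm in}$ be the sum of the entries joining one vertex to its own polygon, and $A_{\rm out}$ the sum joining it to the other polygon. The ratio $A_{\rm out}/A_{\rm in}$ tends to $\infty$ as $p\to0$, and to $0$ as $q\to0$. For $N=2m$, choose the ratio equal to $1$ and take $\lambda_j^\pm=\pm1$.

For $N=2m+1$, add $\ell_0=(\frac12,0,0,0)$. Its entries with the two polygons satisfy $A_+>A_-$, and $A_+/A_-\to1$ as $p\to0$. By continuity we can arrange
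$$\frac{A_{\rm out}}{A_{\rm in}}=\frac{A_+^2+A_-^2}{2A_+A_-}.$$
Then $\lambda_j^+=A_-$, $\lambda_j^-=-A_+$, $\lambda_0=A_{\rm in}(A_+^2-A_-^2)/(2A_+A_-)$ is a kernel vector with no zero entry. ∎

For example, two solitons with relative speed $v$ have $A_{12}=2(1-v^2)/v^2$. Theorem 1 gives scales $(\log t)^{-A_{12}}$ for equal signs and $\pm(\log t)^{A_{12}}$ for opposite signs.

### Method

The starting point is the key idea of [GJZ]. In dimension four, the scaling mode truncated at distance $t$ has logarithmically large mass, and the tails of the other bubbles drive it at leading order. For travelling solitons this suggests $(\lambda'\log t)'\approx t^{-2}A\lambda$, hence $\lambda'\approx-A\lambda/(t\log t)$.

To prove this law we use a dilation functional modelled on [MM2]. We restrict it to the light cone, where it is defined for all finite-energy data and has a flux of good sign. The logarithmic mass makes the remainder in the cone smaller than the soliton tails by a factor $(\log t)^{-1/2}$, so no refined approximate solution is needed. For Theorem 2, localized centres of energy first show that the remainder is square integrable in time. This replaces any assumed rate.

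We also use corrected modulation parameters, as in [JL, GJZ], and the backward shooting argument of [CMM].

## 2. Preliminaries

### 2.1. Conventions

Throughout, $t\ge T_0$ with $T_0$ large, and $s=\log t$. The parameters satisfy, for some $K$,
$$K^{-1}t^{-\delta}\le|\lambda_k|\le Kt^\delta,\qquad|\lambda_j|\le K|\lambda_k|,\qquad|y_k|\le K. \tag{S}$$
Put $\mu=|\lambda|/t$. In Sections 2–5, constants depend only on the velocities, $K$ and $\delta$. They do not depend on the small number $\alpha$ introduced in §2.5. We choose $T_0$ last.

We write $X\lessapprox Y$, or $X=\widetilde O(Y)$, if $|X|\le Ct^{m\delta}Y$ for an absolute integer $m$. This absorbs powers of $s$ and of $|\lambda_k|^{\pm1}$. Only finitely many $m$ occur, and we fix $\delta$ so that always $m\delta<1/100$.

Let $x_k=x-\ell_kt$, $r_k=|x_k|$ and $D_k=\partial_t+\ell_k\cdot\nabla$. Fix $d>0$ such that the balls $\{r_k\le3dt\}$ are disjoint and lie in $\{|x|\le(1-d)t\}$. Fix a smooth radial cutoff $0\le\varphi\le1$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. Put $\varphi_k=\varphi(x_k/(dt))$.

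For $\vec f=(f,\dot f)$, put
$$e_k(\vec f)=\dot f^2+|\nabla f|^2+2\dot f\,\ell_k\cdot\nabla f,\qquad q_k(\vec f)=\dot f^2+|\nabla f|^2+f^2/r_k^2.$$
For a function $\Phi$ attached to soliton $k$, write $\vec\Phi=(\Phi,-\ell_k\cdot\nabla\Phi)$. A quadratic form and its polarization are denoted by the same letter.

The scaling mode is $V_k=\partial_{\lambda_k}W_k$. With $R_k=|\lambda_k|+|x_k-y_k|$,
$$|\nabla^iW_k|\lesssim|\lambda_k|R_k^{-2-i},\qquad|\nabla^iV_k|\lesssim R_k^{-2-i},\qquad|\nabla^i\partial_{\lambda_k}V_k|\lesssim|\lambda_k|R_k^{-4-i}.$$
We use these bounds, and the Hardy and Sobolev inequalities, freely. Since $\int W_k^3=32\pi^2\lambda_k/\gamma_k$,
$$3\int W_k^2V_k=32\pi^2/\gamma_k. \tag{2.1}$$

### 2.2. The cone norm

Define
$$\mathcal K_0(\vec f)=\int_{|x|<t}\Big[\frac t2(\dot f^2+|\nabla f|^2)+\dot f\big(x\cdot\nabla f+\tfrac32f\big)\Big]+\frac34\int_{|x|=t}f^2.$$
With $\nabla^*f=\nabla f+\frac32|x|^{-2}xf$, integration by parts gives
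$$\mathcal K_0(\vec f)=\int_{|x|<t}\Big[\frac t2(\dot f^2+|\nabla^*f|^2)+\dot f\,x\cdot\nabla^*f+\frac{3t}{8|x|^2}f^2\Big].$$
The first two terms together are at least $\frac12(t-|x|)(\dot f^2+|\nabla^*f|^2)$. Thus $\|\vec f\|_t=(\mathcal K_0(\vec f)/t)^{1/2}$ is a seminorm. The Hardy and Sobolev inequalities on a ball give
$$\int_{|x|\le(1-d)t}q_k(\vec f)+\int_{|x|<t}\frac{f^2}{r_k^2}+\|f\|^2_{L^4(|x|\le(1-d)t)}\lesssim\|\vec f\|_t^2\lesssim\|\vec f\|^2. \tag{2.2}$$

### 2.3. One soliton

We use the following standard facts; see [DM]. The form of $-\Delta-3W^2$ on $\dot H^1$ has Morse index one. Its kernel is spanned by $W+x\cdot\nabla W$ and the $\partial_iW$. The negative eigenvalue $-\nu^2$ has a radial eigenfunction $Y$ which, with its derivatives, is $O(e^{-\nu|x|})$.

Let $L_k=-\Delta+(\ell_k\cdot\nabla)^2-3W_k^2$ and $\varpi(\vec f_1,\vec f_2)=\int(f_1\dot f_2-\dot f_1f_2)$. Take for now $t=0$, $\lambda_k=1$, $y_k=0$. The form
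$$H(\vec f)=\int\big(e_k(\vec f)-3W_k^2f^2\big)=\|\dot f+\ell_k\cdot\nabla f\|_{L^2}^2+\langle L_kf,f\rangle$$
has index one, and its kernel is spanned by $\vec V_k$ and the $\partial_i\vec W_k$. Moreover $H(\vec f_1,\vec f_2)=\varpi(\mathcal J\vec f_1,\vec f_2)$, where
$$\mathcal J\vec f=(\dot f,\Delta f+3W_k^2f)+\ell_k\cdot\nabla\vec f.$$

Let $\vec Y^\pm$ be the Cauchy data at $t=0$ of the linearized solutions
$$e^{\pm\nu\gamma_k(t-\ell_k\cdot x)}\,Y(B_k(x-\ell_kt)).$$
They decay exponentially and satisfy
$$\mathcal J\vec Y^\pm=\pm\nu\gamma_k^{-1}\vec Y^\pm,\qquad \varpi(\vec Y^+,\vec Y^-)=-2\nu\int Y^2.$$
Hence $H$ has signature $(1,1)$ on their span. The $H$-orthogonal complement of this span is $\{z^+=z^-=0\}$, where $z^\pm(\vec f)=\varpi(\vec f,\vec Y^\mp)$. On this complement $H$ is therefore nonnegative, and it vanishes only on $\ker H$.

Choose $Z^0,\dots,Z^4\in C_c^\infty$ dual to $V_k,\partial_1W_k,\dots,\partial_4W_k$. The seven functionals $\langle f,Z^i\rangle$, $z^\pm$ are independent. The potential term is compact, so there is $c_0>0$ such that
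$$3\int W_k^2f^2\le(1-c_0)\int e_k(\vec f)+C\sum_\pm z^\pm(\vec f)^2\quad\text{if all }\langle f,Z^i\rangle=0. \tag{2.3}$$
For general parameters we transport these functionals by translation and by the $\mathcal E$-isometric scaling by $|\lambda_k|$. We denote the results by $\langle f,Z_k^i\rangle$ and $z_k^\pm$.

### 2.4. Modulation

Suppose $\vec u(t)$ is close to a sum of solitons satisfying (S). The implicit function theorem gives locally unique $C^1$ parameters such that
$$\vec u=\sum_k\vec W_k+\vec h,\qquad\vec h=(h,g),\qquad\langle h,Z_k^i\rangle=0.$$
The parameters move by at most $C|\lambda|$ times the original distance. Put
$$n=\|\vec h\|,\qquad\mathcal N=\|\vec h\|_t,\qquad z_k^\pm=z_k^\pm(\vec h),\qquad z=(z^+,z^-)\in\mathbb R^{2N}.$$
We always assume that $n$ is small. Note that $\mathcal N+|z|\lesssim n$.

With $U=\sum W_k$, $F=U^3-\sum W_k^3$ and $M_k=D_kW_k=\lambda_k'V_k-y_k'\cdot\nabla W_k$, we have
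$$\partial_t\vec h=\big(g,\ \Delta h+(U+h)^3-U^3+F\big)-\sum_k\vec M_k. \tag{2.4}$$

**Lemma 2.1.** *Put $b_k=4\gamma_k^2t^{-2}(A\lambda)_k$. Then*
$$\Big|F-3\sum_kb_kW_k^2\Big|\lessapprox t^{-3}\sum_k(1+r_k)^{-3},\qquad\Big\|U^2-\sum_kW_k^2\Big\|_{L^2}\lessapprox t^{-2}, \tag{2.5}$$
$$|\lambda'|+|y'|\lesssim\mathcal N,\qquad\Big|\gamma_k|\lambda_k|(z_k^\pm)'\mp\nu z_k^\pm\Big|\lesssim n^2+\mu^2. \tag{2.6}$$

*Proof.* We have $|B_j(\ell_k-\ell_j)|^2=2/(\gamma_k^2A_{jk})$. Hence
$$\sum_{j\ne k}W_j=b_k+\widetilde O\big(t^{-3}(1+r_k)\big)\qquad\text{for }r_k\le dt.$$
Expanding the cube and the square gives (2.5) in these balls. Outside them it follows from the decay of the $W_j$.

Differentiate $\langle h,Z_k^i\rangle=0$. The numbers $\langle M_k,Z_k^i\rangle$ are, up to signs, the components of $(\lambda_k',y_k')$. The term $\langle g+\ell_k\cdot\nabla h,Z_k^i\rangle$ is $O(\mathcal N)$. The remaining terms are $O((n+\mu^2)(|\lambda'|+|y'|))$ and can be absorbed.

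Finally, differentiate $z_k^\pm$ using (2.4). The linear part around $W_k$ gives $\pm\nu z_k^\pm/(\gamma_k|\lambda_k|)$, and $z_k^\pm(\vec M_k)=0$. The terms nonlinear in $h$ and the parameter derivatives of the functional give $O(n^2/|\lambda|)$. The terms involving another soliton give $O(\mu^2/|\lambda|)$. ∎

### 2.5. Weights and coercivity

Fix a smooth nondecreasing $\eta$ with $\eta=1$ on $[0,1]$ and $\eta(r)=r$ for $r\ge2$. For small $\alpha\in(0,\frac12)$, put
$$\rho=ts^{-1/\alpha},\qquad\psi_k=\varphi_k\,\eta(r_k/\rho)^{-\alpha},\qquad\omega_k=\psi_k^2.$$
Then $\rho^{-1}\lessapprox t^{-1}$, $\omega_k=1$ for $r_k\le\rho$, and
$$r_k|\partial_{t,x}\psi_k|\lesssim\alpha\psi_k+s^{-1},\qquad r_k|\partial_{t,x}\omega_k|\lesssim\alpha\omega_k+s^{-2},\qquad r_k\omega_k\lesssim ts^{-2}. \tag{2.7}$$
These derivatives are supported in $\mathcal A_k=\{\rho\le r_k\le2dt\}$.

Set $\theta=1-\sum\omega_k$ and $X=x-\sum\omega_kx_k$. For $r_k\le\rho$ we have $\theta=0$ and $X=t\ell_k$. Define
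$$\mathcal K(\vec f)=\int_{|x|<t}\Big[\frac t2(\dot f^2+|\nabla f|^2)+\dot f\big(X\cdot\nabla f+\tfrac32\theta f\big)\Big]+\frac34\int_{|x|=t}f^2,$$
$$Q(\vec f)=\mathcal K(\vec f)-\frac{3t}2\sum_k\int_{|x|<t}W_k^2f^2,\qquad H_k(\vec f)=\int\omega_k\big(e_k(\vec f)-3W_k^2f^2\big).$$
By (2.2) and (2.7), $\mathcal K=(1+O(s^{-2}))\mathcal K_0$.

**Lemma 2.2.** *Let $\mathcal R=|z|^2+t^{-1/2}n^2$. If $\alpha$ is small, then*
$$Q(\vec h)\ge ct\mathcal N^2-Ct\mathcal R, \tag{2.8}$$
$$H_k(\vec h)\ge c\int\omega_kq_k(\vec h)-C(s^{-2}\mathcal N^2+\mathcal R). \tag{2.9}$$

*Proof.* Let $\psi$ be a cutoff equal to $1$ for $r_k\le t^{1/2}$, with $r_k|\nabla\psi|\lesssim1$. Applying (2.3) to $\psi\vec h$ gives
$$3\int W_k^2h^2\le(1-c_0)\int e_k(\psi\vec h)+C\mathcal R. \tag{2.10}$$

Take $\psi=\psi_k$. By (2.7) and Hardy's inequality,
$$\|h\nabla\psi_k\|_{L^2}\lesssim\alpha\|\psi_k\vec h\|+s^{-1}\mathcal N.$$
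Thus $H_k(\vec h)\ge c\|\psi_k\vec h\|^2-C(s^{-2}\mathcal N^2+\mathcal R)$, which implies (2.9).

For (2.8), take a logarithmic partition $\sum_{k=0}^N\vartheta_k^2=1$. For $k\ge1$ we require $\vartheta_k=1$ for $r_k\le t^{1/2}$ and $\vartheta_k=0$ for $r_k\ge t^{3/4}$. All gradients are $O(1/(sr_k))$ in the $k$th transition region. Then
$$\sum_{k=0}^N\mathcal K_0(\vartheta_k\vec h)=\mathcal K_0(\vec h)+\frac t2\int h^2\sum_{k=0}^N|\nabla\vartheta_k|^2=(1+O(s^{-2}))\mathcal K_0(\vec h).$$
For $k\ge1$ we have $\mathcal K_0(\vartheta_k\vec h)=(1+O(t^{-1/4}))\frac t2\int e_k(\vartheta_k\vec h)$. Sum (2.10) with $\psi=\vartheta_k$ and use $\mathcal K_0(\vartheta_0\vec h)\ge0$. ∎

## 3. Conservation laws

On compact time intervals, solutions are limits in $C_t\mathcal E$ of smooth solutions. We therefore compute with smooth solutions and pass to the limit, keeping the parameter functions fixed. Differential inequalities are understood in integrated form.

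Let $e=\frac12(u_t^2+|\nabla u|^2)-\frac14u^4$ and $p=-u_t\nabla u$, and let $E=\int e$ be the conserved energy. The soliton $\vec W_k$ has energy $E_k=\gamma_kE(W,0)>0$ and momentum $E_k\ell_k$. Define
$$P_k=\int\omega_k(p-\ell_ke),\qquad\Gamma_k=\int\omega_kx_ke,\qquad\mathcal G=E-\sum_kE_k-\sum_k\gamma_k^2\,\ell_k\cdot P_k,$$
$$S_k=\int\omega_k\big(\tfrac12e_k(\vec u)-\tfrac14u^4\big)-\frac{E_k}{\gamma_k^2},\qquad\mathcal D=\mathcal K(\vec u)-\frac t4\int_{|x|<t}u^4-t\sum_k\frac{E_k}{\gamma_k^2}.$$

**Lemma 3.1.** *We have*
$$|P_k'|\lessapprox t^{-1}(\mathcal N^2+t^{-2}),\qquad|\Gamma_k'-P_k|\le C\alpha\mathcal N^2+\widetilde O(t^{-2}), \tag{3.1}$$
$$|P_k|\le Cn+\widetilde O(t^{-2}),\qquad|\Gamma_k-E_ky_k|\le Cts^{-2}n^2+\widetilde O(t^{-1}), \tag{3.2}$$
$$|S_k-\tfrac12H_k(\vec h)|+t^{-1}|\mathcal D-Q(\vec h)|\le Cn^3+\widetilde O(t^{-1}n+t^{-2}), \tag{3.3}$$
$$cn^2-C|z|^2-\widetilde O(t^{-2})\le\mathcal G\le Cn^2+\widetilde O(t^{-2}). \tag{3.4}$$

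*Proof.* We have $e_t+\operatorname{div}p=0$, and $p_t$ is the divergence of a tensor bounded by $C(u_t^2+|\nabla u|^2+u^4)$. In particular,
$$\Gamma_k'-P_k=\int x_k(e\,\partial_t\omega_k+p\cdot\nabla\omega_k).$$
Since $\int_{\mathcal A_k}(q_k(\vec u)+u^4)\le C\mathcal N^2+\widetilde O(t^{-2})$, (3.1) follows from (2.7).

For the other estimates, put $W_k^\flat=\varphi(2x_k/\rho)W_k$ and $\vec f=\vec u-\sum\vec W_k^\flat$. Then $\|\vec f-\vec h\|\lessapprox t^{-1}$. On $\{r_k\le\rho\}$ we also have
$$|f-h|\lessapprox t^{-2},\qquad|\nabla(f-h)|+|\dot f-g|\lessapprox t^{-3}.$$
We expand each functional in powers of $\vec f$.

For $P_k$, the constant term is $\widetilde O(t^{-2})$. The pointwise bounds show that the linear term is $O(n)+\widetilde O(t^{-2})$. The rest is $O(\|\vec f\|^2)$.

For $\Gamma_k$, the constant term is $E_ky_k+\widetilde O(t^{-1})$ by parity. The linear term is $\widetilde O(\|\vec f\|)$, and the rest is $O(ts^{-2}\|\vec f\|^2)$. Young's inequality gives (3.2).

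On the support of $W_k^\flat$, the integrands of $S_k$ and $\mathcal D/t$ both equal $\frac12e_k(\vec u)-\frac14u^4$. The integral of this density over $\mathbb R^4$ has $\vec W_k$ as a critical point, with value $E_k/\gamma_k^2$. So the constant terms are $\widetilde O(t^{-2})$ and the linear terms are $\widetilde O(t^{-1}\|\vec f\|)$. The quadratic terms are $\frac12H_k(\vec f)$ and $Q(\vec f)/t$, up to $\widetilde O(t^{-1}\|\vec f\|^2)$. This proves (3.3).

Finally, $1+\gamma_k^2|\ell_k|^2=\gamma_k^2$ gives the identity
$$\mathcal G=\int\theta e+\sum_k\gamma_k^2S_k.$$
Here $\int\theta e=\frac12\int\theta(g^2+|\nabla h|^2)$, up to the error in (3.3). Now (2.9) and (3.3) give (3.4). ∎

**Lemma 3.2 (dilation inequality).** *Let $\mathcal U$ be zero or a sum of solitons with $C^1$ parameters. Put*
$$G=\tfrac14(\mathcal U+v)^4-\tfrac14\mathcal U^4-\mathcal U^3v,\qquad G_v=\partial_vG,\qquad G_{\mathcal U}=3\mathcal Uv^2+v^3.$$
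*Suppose $\vec v=(v,w)$ satisfies $\partial_t\vec v=(w,\Delta v+G_v)+\vec\phi$. Then $\mathcal H=\mathcal K(\vec v)-t\int_{|x|<t}G$ satisfies*
$$\begin{aligned}\mathcal H'\ge{}&\sum_k\int\omega_k\big(\tfrac12e_k(\vec v)-G\big)-C_1\sum_k\int_{\mathcal A_k}(\alpha\omega_k+s^{-2})\big(q_k(\vec v)+|G|\big)\\&+\int_{|x|<t}\theta\big(\tfrac32vG_v-5G\big)\\&-\int_{|x|<t}(t\,\mathcal U_t+X\cdot\nabla\mathcal U)G_{\mathcal U}+2\mathcal K(\vec\phi,\vec v)-t\int_{|x|<t}G_v\phi.\end{aligned} \tag{3.5}$$

*Proof.* The last two terms are the contribution of $\vec\phi$, so assume $\vec\phi=0$. Put $\mathsf e=\frac12(w^2+|\nabla v|^2)-G$ and $\mathsf l=\frac12(w^2-|\nabla v|^2)+G$. Then
$$\begin{aligned}\partial_t(t\mathsf e)={}&\operatorname{div}(tw\nabla v)+\mathsf e-t\,\mathcal U_tG_{\mathcal U},\\ \partial_t(wX\cdot\nabla v)={}&\operatorname{div}\big(\mathsf lX+(X\cdot\nabla v)\nabla v\big)+wX_t\cdot\nabla v-\mathsf l\operatorname{div}X\\&-\textstyle\sum_{i,j}\partial_iX^j\,\partial_iv\,\partial_jv-(X\cdot\nabla\mathcal U)G_{\mathcal U},\\ \partial_t(\theta vw)={}&\operatorname{div}(\theta v\nabla v)+\theta(w^2-|\nabla v|^2+vG_v)+v(\theta_tw-\nabla\theta\cdot\nabla v).\end{aligned}$$
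Up to $O(\sum r_k|\partial_{t,x}\omega_k|)$, we have $\partial_iX^j=\theta\delta_{ij}$ and $X_t=\sum\omega_k\ell_k$. Adding the three identities with coefficients $1,1,\frac32$ gives the interior terms of (3.5).

On $|x|=t$ we have $X=x$ and $\theta=1$. The divergences, the motion of the boundary, and the derivative of $\frac34\int_{|x|=t}v^2$ add up to
$$t\int_{|x|=t}\Big(w+\partial_rv+\frac{3v}{2t}\Big)^2\ge0.\qquad∎$$

For $\alpha$ small, (2.9) implies
$$\tfrac12H_k(\vec h)-2C_1\int_{\mathcal A_k}(\alpha\omega_k+s^{-2})q_k(\vec h)\ge-C(s^{-2}\mathcal N^2+\mathcal R). \tag{3.6}$$

## 4. The logarithmic gain

We call the sets $\{r_j\le2t^{1/2}\}$ the *cores*.

**Lemma 4.1.** *For all $\vec f\in\mathcal E$,*
$$|Q(\vec V_k,\vec f)|\lesssim s^{1/4}\|\vec f\|_t,\qquad|Q(\partial_i\vec W_k,\vec f)|+|H_j(\vec V_k,\vec f)|\lessapprox t^{-1}\|\vec f\|.$$
*If $\vec f$ is supported in the cores, then also $|Q(\vec V_k,\vec f)|\lessapprox t^{-1}\|\vec f\|$.*

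*Proof.* Let $\Phi$ be $V_k$ or $\partial_iW_k$. Put $\Phi_1=\varphi_k\Phi$ and $\Phi_2=\Phi-\Phi_1$. Then
$$\begin{aligned}2Q(\vec\Phi,\vec f)={}&t\int fL_k\Phi_1+\int(1-\omega_k)\Big[\dot f\,(x_k\cdot\nabla+\tfrac32)\Phi_1-(\ell_k\cdot\nabla\Phi_1)(x_k\cdot\nabla+\tfrac32)f\Big]\\&+2\mathcal K(\vec\Phi_2,\vec f)-3t\int_{|x|<t}\Big(W_k^2\Phi_2+\sum_{j\ne k}W_j^2\Phi\Big)f.\end{aligned}$$

Take $\Phi=V_k$. Since $L_kV_k=0$, the function $L_k\Phi_1$ is $O(t^{-4})$ and is supported where $dt\le r_k\le2dt$. Also $\|\vec\Phi_2\|\lesssim t^{-1}$. So the first and third terms are $O(\|\vec f\|_t)$. The fourth is $\widetilde O(t^{-1}\|\vec f\|_t)$. The second is bounded by
$$C\int_{\mathcal A_k}r_k^{-2}q_k(\vec f)^{1/2}\lesssim\sqrt{\log(t/\rho)}\,\|\vec f\|_t\le s^{1/4}\|\vec f\|_t.$$

For $\Phi=\partial_iW_k$, the first three bounds gain a factor $\widetilde O(t^{-1})$, and the fourth still holds.

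If $\Phi=V_k$ and $\vec f$ is supported in the cores, the first two terms vanish. The third is $O(t^{-1}\|\vec f\|)$, because $\nabla V_k$ has $L^2$ norm $O(t^{-2})$ on the other cores.

The bound for $H_j$ follows from $\vec V_k\in\ker H$ and $\int_{r_k\ge\rho}q_k(\vec V_k)\lessapprox t^{-2}$. ∎

**Proposition 4.2.** *Let $I=[t_1,T]$, or $I=[t_1,\infty)$ with $T=\infty$, where $t_1\ge T_0$. Assume (S) and*
$$n\le t^{-9/10},\qquad|z|\le2t^{-3/2}\qquad\text{on }I. \tag{4.1}$$
*If $T<\infty$, assume also $n(T)\le T^{-4/3}$. Then $\mathcal N\lesssim\mu s^{-1/2}$ on $I$.*

*Proof.* Call a term *negligible* if it is $O(t^{-11/5})$. This applies to $\widetilde O(n^3+t^{-1/2}n^2+t^{-2}n+|z|^2)$.

*Step 1: slower scales.* Put $\chi_k=\varphi(x_k/t^{2\delta})$ and $I_k=\int\chi_kV_k^2$. By (S), $I_k$ is comparable to $s$. Define
$$\tilde\lambda_k=\lambda_k+I_k^{-1}\langle h,\chi_kV_k\rangle.$$
Then $|\tilde\lambda-\lambda|\lessapprox n$ and $|I_k'|\lessapprox n+t^{-1}$. By (2.4) and (2.6),
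$$\frac d{dt}\langle h,\chi_kV_k\rangle=\langle g+\ell_k\cdot\nabla h+y_k'\cdot\nabla W_k,\ \chi_kV_k\rangle-\lambda_k'I_k+\widetilde O(n^2+t^{-1}n).$$
The pairing on the right is $O(s^{1/2}\mathcal N)$. The term $\lambda_k'$ cancels in $\tilde\lambda_k'$, so
$$|\tilde\lambda'|\lesssim s^{-1/2}\mathcal N+t^{-1/2}n. \tag{4.2}$$

A tilde now marks objects built from $(\tilde\lambda,y)$. Let
$$\vec v=(v,w)=\vec u-\sum_k\vec W_k[\tilde\lambda_k,y_k].$$
In $\mathcal E$ we have $\vec v-\vec h=\sum(\lambda_k-\tilde\lambda_k)\vec V_k+\widetilde O(n^2)$. So $\|\vec v\|\lessapprox n$, and Lemma 4.1 shows that
$$t^{-1}\big(Q(\vec v)-Q(\vec h)\big)\quad\text{and}\quad H_k(\vec v)-H_k(\vec h)\quad\text{are negligible.} \tag{4.3}$$
Cutting off at $r_j\sim t^{1/2}$, we can also write
$$\vec v=\vec h+\vec f_1+\vec f_2,\qquad\|\vec f_1\|\lessapprox n,\qquad\|\vec f_2\|\lessapprox t^{-1/2}n, \tag{4.4}$$
with $\vec f_1$ supported in the cores. Finally, $\|\tilde U^2-\sum W_k^2\|_{L^2}\lessapprox n+t^{-2}$.

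*Step 2: the quadratic terms.* Apply Lemma 3.2 with $\mathcal U=\tilde U$ and $\vec\phi=(0,\tilde F)-\sum\vec{\tilde M}_k$. By (4.3), (4.4) and (3.6), the first line of (3.5) is at least $-Cs^{-2}\mathcal N^2$, up to negligible terms. The second line is $\widetilde O(t^{-2}n^2+n^4)$, which is negligible.

*Step 3: the modulation terms.* We have
$$t\tilde U_t+X\cdot\nabla\tilde U=\sum_k\big(t\tilde M_k+(X-t\ell_k)\cdot\nabla\tilde W_k\big).$$
The factor $X-t\ell_k$ vanishes for $r_k\le\rho$ and is $O(r_k)$ elsewhere. So the second summand is $\widetilde O(t^{-1})$ in $L^4$, and its contribution is negligible.

Since $G_v=3\tilde U^2v+G_{\mathcal U}$, the terms $t\tilde M_kG_{\mathcal U}$ in the last line of (3.5) cancel exactly. By (2.5), the remaining terms containing $\tilde M_k$ equal $-2\tilde Q(\vec{\tilde M}_k,\vec v)$, up to a negligible error. Lemma 4.1, applied with the parameters $(\tilde\lambda,y)$, together with (4.2) and (4.4), gives
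$$|\tilde Q(\vec{\tilde M}_k,\vec v)|\lesssim s^{-1/4}\mathcal N^2+t^{-11/5}.$$

*Step 4: the interaction.* The only term left is $\int_{|x|<t}\tilde F\,(tw+X\cdot\nabla v+\frac32\theta v)$. By (2.5), up to $\widetilde O(t^{-2}n)$ it equals
$$\sum_k3t\tilde b_k\int\tilde W_k^2(w+\ell_k\cdot\nabla v).$$
Put $\mathcal C=\sum_k3t\tilde b_k\int\tilde W_k^2v=\widetilde O(t^{-1}n)$. Since $w+\ell_k\cdot\nabla v=D_kv+\sum_j\tilde M_j$, the last display equals
$$\mathcal C'-\sum_k\Big[3(t\tilde b_k)'\int\tilde W_k^2v+6t\tilde b_k\int\tilde W_k\tilde M_kv\Big]+\sum_{j,k}3t\tilde b_k\int\tilde W_k^2\tilde M_j.$$
The bracket and the terms with $j\ne k$ are $\widetilde O(t^{-2}n+t^{-1}n^2)$. By (2.1) and parity, the terms with $j=k$ are $O(\mu|\tilde\lambda'|)$.

*Step 5: integration.* Let $\mathcal H_*=\mathcal H-\mathcal C$. Steps 2–4 and (4.2) give
$$\mathcal H_*'\ge-C\big(s^{-1/4}\mathcal N^2+s^{-1/2}\mu\mathcal N+t^{-11/5}\big).$$
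By (2.8) and (4.3),
$$ct\mathcal N^2-Ct^{-6/5}\le\mathcal H_*\le Ctn^2+Ct^{-6/5}.$$
Since $t^{-11/5}\lesssim\mu^2/s$, Young's inequality gives
$$(t^{1/4}\mathcal H_*)'\ge-Ct^{1/4}\mu^2/s.$$

Integrate from $t$ to $T$. The terminal term is at most $CT^{-19/20}$ if $T<\infty$, and tends to zero otherwise. With
$$\Lambda(t)=\sup_{\tau\in I,\ \tau\ge t}(t/\tau)^{1/4}|\lambda(\tau)|<\infty,$$
we obtain $\mathcal N(t)\lesssim\Lambda(t)/(t\sqrt s)$.

Inserting this in (4.2) gives $|\tilde\lambda'(\tau)|\lesssim s^{-1}\tau^{-1}(\tau/t)^{1/4}\Lambda(t)$ for $\tau\ge t$. Since $\frac12|\lambda|\le|\tilde\lambda|\le2|\lambda|$, integration yields
$$\Lambda(t)\le4|\lambda(t)|+Cs^{-1}\Lambda(t).$$
Thus $\Lambda\lesssim|\lambda|$, and the proposition follows. ∎

## 5. The equation for the scales

We test (2.4) against a truncation of the linearized solution "proper time times scaling mode". Fix $k$, and put $\bar x=x_k-y_k$ and $\chi=\varphi(\bar x/(dt))$. Define the pair $\boldsymbol\Psi=(\Psi,\dot\Psi)$ by
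$$\Psi=(t-\gamma_k^2\,\ell_k\cdot\bar x)\,\chi V_k,\qquad\dot\Psi=\chi V_k-\ell_k\cdot\nabla\Psi.$$
Set
$$\Omega_k=\frac{\varpi(\vec h,\boldsymbol\Psi)}{128\pi^2\gamma_k},\qquad s_k=\log\frac t{|\lambda_k|},\qquad\zeta_k=\lambda_k+\frac{\Omega_k-\Omega_k(T)}{s_k}. \tag{5.1}$$
The term $\Omega_k(T)$ is omitted if $T=\infty$.

**Proposition 5.1.** *Under the hypotheses of Proposition 4.2, we have $|\zeta-\lambda|\lesssim|\lambda|/s$ and*
$$|ts\,\zeta'+A\zeta|\lesssim\Big(s^{-1/2}+s^{-1}\big|\log|\zeta|\big|\Big)|\zeta|. \tag{5.2}$$

*Proof.* We have $\varpi(\vec h,\boldsymbol\Psi)=\langle h,\chi V_k\rangle+\langle\ell_k\cdot\nabla h-g,\Psi\rangle$. Hence $|\Omega_k|\lesssim t\sqrt s\,\mathcal N\lesssim|\lambda|$. If $T<\infty$, also $|\Omega_k(T)|\le T^{-1/4}\lesssim|\lambda(t)|$. This proves the first claim.

Differentiate $\varpi(\vec h,\boldsymbol\Psi)$ using (2.4). There are five kinds of terms.

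*(a) The linear flow around $W_k$, with frozen parameters.* This contributes
$$\langle g,\dot\Psi-\partial_t\Psi\rangle+\langle h,\partial_t\dot\Psi-\Delta\Psi-3W_k^2\Psi\rangle.$$
Without the cutoff, both test functions vanish by Lorentz invariance. With it, they are supported where $|\bar x|\sim t$, and are $O(t^{-2})$ and $O(t^{-3})$ respectively. The contribution is $O(\mathcal N)$.

*(b) Parameter derivatives and nonlinear terms.* We have
$$\|\partial_{\lambda_k,y_k}\Psi\|_{L^2}+t\|\partial_{\lambda_k,y_k}(\chi V_k)\|_{L^2}+\|\Psi\|_{L^4}\lesssim1/\mu.$$
By (2.2) and (2.6), these terms are $O(\mathcal N^2/\mu)=O(\mathcal N)$.

*(c) The other solitons.* The term $\langle(U^2-W_k^2)h,\Psi\rangle$ is $\widetilde O(t^{-1}\mathcal N)$. For $j\ne k$, we have $|M_j|+t|\nabla M_j|\lesssim t^{-2}\mathcal N$ on the support of $\chi$. Also $\|\Psi\|_{L^1}+t\|\dot\Psi\|_{L^1}\lesssim t^3$. Thus $\varpi(\vec M_j,\boldsymbol\Psi)=O(\mathcal N)$.

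*(d) The term $-\varpi(\vec M_k,\boldsymbol\Psi)$.* Since $V_k\sim8|B_k\bar x|^{-2}$ at infinity,
$$\begin{aligned}\varpi(\vec V_k,\boldsymbol\Psi)&=\int\chi V_k^2+\int(t-\gamma_k^2\,\ell_k\cdot\bar x)\,\chi\,\ell_k\cdot\nabla(V_k^2)\\&=\gamma_k^2\int\chi V_k^2+O(1)=128\pi^2\gamma_ks_k+O(1).\end{aligned}$$
By parity, $\varpi(\partial_i\vec W_k,\boldsymbol\Psi)=2t\langle\ell_k\cdot\nabla\partial_iW_k,\chi V_k\rangle$. This is $O(\mu)$, because scale invariance gives
$$\langle\partial_i\partial_jW_k,V_k\rangle=-\tfrac12\,\partial_{\lambda_k}\int\partial_iW_k\,\partial_jW_k=0.$$

*(e) The interaction.* By (2.1), (2.5) and parity,
$$-\langle F,\Psi\rangle=-\frac{32\pi^2}{\gamma_k}\,tb_k+\widetilde O(t^{-2})=-128\pi^2\gamma_k\frac{(A\lambda)_k}t+\widetilde O(t^{-2}).$$

Adding these terms and using Proposition 4.2, we get
$$\Omega_k'+s_k\lambda_k'=-(A\lambda)_k/t+O(\mu s^{-1/2}).$$
Moreover $|s_k'|\lesssim1/t$, since $|\lambda'|\lesssim\mathcal N\lesssim\mu$. Therefore
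$$\zeta_k'=-\frac{(A\lambda)_k}{ts_k}+O(\mu s^{-3/2}).$$
As $s_k=s-\log|\lambda_k|$, this gives (5.2). ∎

## 6. Proof of Theorem 1

We use the following consequence of the local Cauchy theory [KM]. Data within a small absolute distance of a compact subset of $\mathcal E$ have free evolutions that are small in $L^3_tL^6_x$ on a uniform time interval. Hence a solution that stays this close to a compact set can be continued, with uniform $L^3_tL^6_x$ bounds on bounded intervals.

**Terminal data.** Choose $\sigma\in(\frac13,\frac12)$ such that $\kappa+\sigma$ is not an eigenvalue of $A$. Let $\Pi$ be the spectral projection of $A$ for $(\kappa+\sigma,\infty)$, and put
$$\mathcal B=\{(\xi_T,z_T)\in\operatorname{Ran}\Pi\times\mathbb R^N:\ |\xi_T|\le1,\ |z_T|\le1\}.$$
For $T>T_0$ and $(\xi_T,z_T)\in\mathcal B$, prescribe
$$\lambda(T)=(\log T)^{-\kappa}\big(a+(\log T)^{-\sigma}\xi_T\big),\qquad y(T)=y^\infty,$$
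$$z^+(T)=0,\qquad z^-(T)=T^{-3/2}z_T.$$

To construct $\vec h(T)$, take smooth compactly supported pairs dual to the seven functionals of §2.3, and transport them to each soliton. Their pairing matrix with the $7N$ functionals is the identity plus $o(1)$. So a linear combination has the prescribed $z^\pm(T)$ and satisfies the orthogonality conditions. It depends continuously on $(\xi_T,z_T)$, and $n(T)\lesssim T^{-3/2}$.

Solve (1.1) backward from $T$. Define $\zeta$ by (5.1), and put $\xi=s^\sigma(s^\kappa\zeta-a)$. Then $\xi(T)=\xi_T$. Let $[T_*,T]\subset[T_0,T]$ be the maximal interval on which the decomposition exists and
$$n\le t^{-9/10},\qquad|y_k-y_k^\infty|\le1,\qquad|s^\kappa\lambda_k-a_k|\le|a_k|/2, \tag{6.1}$$
$$t^{3/2}|z^+|\le1,\qquad|(1-\Pi)\xi|\le1, \tag{6.2}$$
$$t^{3/2}|z^-|\le1,\qquad|\Pi\xi|\le1. \tag{6.3}$$
These bounds imply (S) and (4.1). So Propositions 4.2 and 5.1 apply, with constants independent of $T$.

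**The bounds (6.1) are strict.** We have $\mathcal N\lessapprox t^{-1}$, so (3.1) gives $|P_k(t)-P_k(T)|\lessapprox t^{-2}$. Conservation of $E$ and (3.4) at time $T$ give $\mathcal G(t)\lessapprox t^{-2}$. Hence $n\lessapprox t^{-1}$, again by (3.4).

By (3.2), $|P_k(T)|\lesssim T^{-3/2}$. Thus $|\Gamma_k'|\lessapprox t^{-3/2}$, and (3.2) yields $|y_k-y_k^\infty|\lessapprox t^{-1/2}$. Finally, $|\xi|\le2$ gives $|s^\kappa\lambda-a|\lesssim s^{-\sigma}$. In particular,
$$\Big\|\vec u(t)-\sum_k\vec W_k[a_ks^{-\kappa},y_k^\infty]\Big\|\lesssim s^{-\sigma}\qquad\text{on }[T_*,T]. \tag{6.4}$$

**Exit directions.** By (5.2) and (2.6),
$$ts\,\xi'=(\kappa+\sigma-A)\xi+O(s^{\sigma-1/2}),\qquad\gamma_k|\lambda_k|(z_k^\pm)'=\pm\nu z_k^\pm+\widetilde O(t^{-2}).$$
If either quantity in (6.2) equals $1$, its derivative is strictly positive. Both vanish at $T$, so neither reaches $1$ backward in time. If either quantity in (6.3) equals $1$, its derivative is strictly negative, so the solution exits immediately backward in time.

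Suppose $T_*>T_0$ for every point of $\mathcal B$. Then exit occurs through (6.3), transversally, so $T_*$ is continuous on $\mathcal B$. On $\partial\mathcal B$ it equals $T$. The map
$$(\xi_T,z_T)\mapsto\big(\Pi\xi(T_*),\ T_*^{3/2}z^-(T_*)\big)$$
would retract $\mathcal B$ onto $\partial\mathcal B$, contradicting Brouwer's theorem. So for each $T$ there is a solution $u_T$ satisfying (6.4) on $[T_0,T]$.

**Passage to the limit.** On bounded intervals, $\vec u_T$ is bounded in $L^\infty_t\mathcal E$ and $u_T$ is bounded in $L^3_tL^6_x$. By the equation, $\vec u_T$ is equicontinuous in time with values in distributions. Along a sequence $T\to\infty$, $\vec u_T(t)$ therefore converges weakly in $\mathcal E$ for every $t$. By Rellich's theorem, $u_T$ also converges in $L^3_{\rm loc}$ of spacetime.

The limit solves (1.1), and $u^3\in L^1_{t,\rm loc}L^2_x$, so $\vec u\in C([T_0,\infty),\mathcal E)$. It satisfies (6.4) by weak lower semicontinuity. ∎

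## 7. Proof of Theorem 2

Replace the given parameters by the modulated ones. This multiplies each $\lambda_k$ by $1+o(1)$ and changes $y_k$ by $o(1)$. For large $t$, (S) holds, $\lambda$ is bounded, and $n\to0$. The main task is to prove (4.1).

By (3.2) and (3.4), $P_k\to0$ and $\mathcal G\to0$. Hence $E=\sum E_k$, and (3.4) becomes
$$cn^2\le-\sum_k\gamma_k^2\,\ell_k\cdot P_k+C|z|^2+\widetilde O(t^{-2}). \tag{7.1}$$

**Step 1: $n$ is square integrable.** Put
$$\mathcal Z=\frac1{2\nu}\sum_k\gamma_k|\lambda_k|\big((z_k^+)^2-(z_k^-)^2\big).$$
This function is bounded, and (2.6) gives $\mathcal Z'=|z|^2+O(n^3+t^{-2})$. The constants in (7.1) do not depend on $\alpha$. So for $\alpha$ small, (3.1) gives
$$\frac c2n^2\le\frac d{dt}\Big(C\mathcal Z-\sum_k\gamma_k^2\,\ell_k\cdot\Gamma_k\Big)+\widetilde O(t^{-2}).$$
From now on $\alpha$ is fixed, and constants may depend on $u$.

Let $J(t)=\int_{T_0}^tn^2$. Since the $y_k$ are bounded, integration and (3.2) give
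$$J\le C+Cts^{-2}J'.$$
If $J$ were unbounded, then $tJ'\ge2J$ for large $t$, so $J\gtrsim t^2$. This contradicts $n\to0$. Therefore
$$\int_{T_0}^\infty n^2<\infty,\qquad\liminf_{t\to\infty}tn^2=0. \tag{7.2}$$
Integrating (3.1) from infinity now gives $|P_k|\lessapprox t^{-1}$.

**Step 2: the exponential modes.** Suppose $|P_k|\lessapprox t^{-\beta}$ for all $k$, where $1\le\beta<2$. We claim that
$$n^2+|z|\lessapprox t^{-\beta}. \tag{7.3}$$
By (7.1), $n^2+\mu^2\lesssim|z|^2+\epsilon$, where $\epsilon=t^{m\delta-\beta}$. Then (2.6) gives, almost everywhere,
$$|\lambda|\,|z^+|'\ge c|z^+|-C(|z|^2+\epsilon),\qquad|\lambda|\,|z^-|'\le-c|z^-|+C(|z|^2+\epsilon).$$
Since $z\to0$, it follows that $|\lambda|(|z^+|-|z^-|)'\ge\frac c2(|z^+|+|z^-|)-C\epsilon$.

If $|z^+|-|z^-|$ exceeded a large multiple of the decreasing function $\epsilon$ at a late time, it would increase from then on. This contradicts $z\to0$. Thus $|z^+|\le|z^-|+C\epsilon$, and so
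$$|\lambda|\,|z^-|'\le-\tfrac c2|z^-|+C\epsilon.$$
As $\lambda$ is bounded, $|z^-|/\epsilon$ decreases whenever it is large. Hence $|z|\lesssim\epsilon$, which proves (7.3).

**Step 3: improving the rate.** Assume (7.3). Then $\mathcal R$ and the error in (3.3) are $\widetilde O(t^{-1-\beta/2})$.

Apply Lemma 3.2 with $\mathcal U=0$, $\vec v=\vec u$ and $\vec\phi=0$. The second line of (3.5) is $\frac14\int_{|x|<t}\theta u^4\ge0$, and the third line vanishes. Also $\int_{\mathcal A_k}q_k(\vec u-\vec h)\lessapprox t^{-2}$. So (3.3) and (3.6) give
$$\mathcal D'\ge-Cs^{-2}\mathcal N^2-\widetilde O(t^{-1-\beta/2}).$$
By (2.8) and (3.3),
$$ct\mathcal N^2-\widetilde O(t^{-\beta/2})\le\mathcal D\le Ctn^2+\widetilde O(t^{-\beta/2}).$$
Combining these inequalities, we obtain
$$\big(e^{-C/s}\mathcal D\big)'\ge-\widetilde O(t^{-1-\beta/2}).$$

By (7.2), $\liminf_{t\to\infty}\mathcal D\le0$. Integrating to infinity along a suitable sequence gives $\mathcal D\le\widetilde O(t^{-\beta/2})$. Hence $\mathcal N^2\lessapprox t^{-1-\beta/2}$, and (3.1) gives $|P_k|\lessapprox t^{-1-\beta/2}$.

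Thus $\beta$ can be replaced by $1+\beta/2$. Starting from $\beta=1$, three iterations give $\frac32,\frac74,\frac{15}8$. Estimate (7.3) with $\beta=\frac{15}8$ implies (4.1) for large $t$.

**Step 4: asymptotics.** Proposition 5.1 now applies with $T=\infty$. Put $\varsigma=\log\log t$. By (S) and (5.2), $|d\zeta/d\varsigma|\lesssim|\zeta|$, so $|\log|\zeta||\lesssim\varsigma$. Using (5.2) again, we can write
$$\frac{d\zeta}{d\varsigma}=\big(-A+R(\varsigma)\big)\zeta,$$
with a continuous matrix $R(\varsigma)=O(e^{-\varsigma/2})$.

We apply Levinson's theorem [E, Chapter 1]. For a constant diagonalizable matrix $A$ and an integrable $R$, it gives a fundamental system of solutions $e^{-\kappa_i\varsigma}(a^{(i)}+o(1))$, where $(a^{(i)})$ is a basis with $Aa^{(i)}=\kappa_ia^{(i)}$.

Expand $\zeta\ne0$ in this system, and let $\kappa$ be the smallest eigenvalue that occurs. Then $s^\kappa\zeta\to a\ne0$ with $Aa=\kappa a$. Since $|\zeta-\lambda|\lesssim|\lambda|/s$, also $s^\kappa\lambda\to a$. The scales are comparable, so $a$ has no zero entry. They are bounded, so $\kappa\ge0$. ∎
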